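\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\Gm}{\mathbb{G}_m}
\newcommand*{\Ecal}{\mathcal{E}}
\newcommand*{\Hcal}{\mathcal{H}}
\newcommand*{\Ical}{\mathcal{I}}
\newcommand*{\Lcal}{\mathcal{L}}
\newcommand*{\Ocal}{\mathcal{O}}
\newcommand*{\Ucal}{\mathcal{U}}
\newcommand*{\Vcal}{\mathcal{V}}
\newcommand*{\Zcal}{\mathcal{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
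\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[An explicit Noether--Lefschetz theorem for degrees of cycles]{An explicit Noether--Lefschetz theorem \\ for the degree of algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among the hypersurfaces of degree $d\ge2n$ in $\PP^{n+1}$, consider those containing a curve whose degree is not divisible by $d$.
We prove that this locus has codimension exactly $d-2n+1$, and that for $d\ge2n+2$ its only largest component consists of the hypersurfaces containing a line.
This is a sharp quantitative form of a conjecture of Griffiths and Harris, which Paulsen proved for a set of degrees of positive density.
We also find the largest component for subvarieties of dimension $k\ge2$ when $d\ge6(n+1-k)$.
The divisibility statement extends to complete intersections in an arbitrary projective variety and, away from $p$, to characteristic $p$.
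\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\CC$ unless we say otherwise.

By the Noether--Lefschetz theorem, the degree of a curve on a very general surface of degree $d\ge4$ in $\PP^3$ is a multiple of $d$.
Griffiths and Harris \cite{GH} predicted the same for threefolds of degree $d\ge6$, and Paulsen \cite{Paulsen} stated the problem in every dimension:
\begin{conjecture}\label{conj}
If $d\ge2n$, then $d$ divides the degree of each subvariety of positive dimension on a very general hypersurface of degree $d$ in $\PP^{n+1}$.
\end{conjecture}

We study a finer question: how special must a hypersurface be for this divisibility to fail?
Put $V=\CC^{n+2}$ and $R_d=\Sym^dV^\vee$, and let $X_f\subset\PP^{n+1}$ be the zero locus of $f\in R_d$.
For $1\le k\le n$ and $d\ge2$, define
\begin{align*}
\Ecal_k&=\{f\in R_d\mid X_f\text{ contains a subvariety $Z$ with $\dim Z=k$, $d\nmid\deg Z$}\}\;,\\
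\Lcal_k&=\{f\in R_d\mid X_f\text{ contains a $k$-plane}\}\subset\Ecal_k\;.
\end{align*}
The set $\Ecal_k$ is a countable union of closed subsets.
Conjecture~\ref{conj} says that $\Ecal_1$ has positive codimension for $d\ge2n$.

\subsection{Earlier results}
Koll\'ar \cite{Trento} obtained the first divisibility results for $n\ge3$ by specializing to a generic projection of a suitable polarized variety; see also \cite{DHS}.
Paulsen \cite{Paulsen} combined these examples with degenerations to reducible hypersurfaces.
He proved Conjecture~\ref{conj} for a set of degrees of positive density, all of them coprime to $n!$ and free of large prime power factors.
For $n=3$, this set has density about $1.6\%$ and begins with $5005$.

Lower bounds for the degree are known in greater generality.
Wu \cite{Wu} showed that $\deg C\ge d$ for curves on a general threefold of degree $d\ge6$.
Chen, Church and Zhao \cite{CCZ} showed that $\deg C\ge d_1\cdots d_r$ on a general complete intersection of sufficiently large multidegree $(d_1,\ldots,d_r)$.

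The model for our question is the explicit Noether--Lefschetz theorem of Green and Voisin \cite{Green88,Green89,Voisin}.
It says that the Noether--Lefschetz locus of surfaces in $\PP^3$ has codimension $d-3$, and that for $d\ge5$ only the surfaces containing a line attain this value.
Otwinowska \cite{Otwinowska} proved an analogue for $n=2k$ and $d\gg0$.
These results rest on the variation of the Hodge structure on $H_{2k}(X)$.
For $2k<n$ this Hodge structure is constant, and the problem concerns only torsion in the cokernel of the cycle class map.

\subsection{Main results}
Our main theorem determines the codimension of $\Ecal_1$ in the whole range of Conjecture~\ref{conj}.
\begin{theorem}\label{thm:main}
Let $n\ge1$ and $d\ge2n$.
Then $\Lcal_1$ is a component of $\Ecal_1$ of codimension $d-2n+1$.
Every other component has codimension at least
\[ \lfloor 3d/2\rfloor-3n+1=(d-2n+1)+(\lfloor d/2\rfloor-n)\;. \]
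\end{theorem}
Thus the conclusion of Conjecture~\ref{conj} holds for the very general member of \emph{every} irreducible family of codimension at most $d-2n$.
For $d\ge2n+2$, the locus $\Lcal_1$ is the unique largest component.
For $2\le d<2n$, all hypersurfaces contain lines and $\Ecal_1=R_d$.

Linear spaces play the same role for cycles of higher dimension:
\begin{theorem}\label{thm:planes}
Let $2\le k\le n$ and $d\ge6(n+1-k)$.
Then $\Lcal_k$ is a component of $\Ecal_k$ of codimension $\binom{d+k}k-(k+1)(n+1-k)$.
Every other component has codimension at least $\binom{d+k}k$.
\end{theorem}
For $k\ge2$ and smaller $d$, we only obtain lower bounds; see Remark~\ref{rem:short}.

The divisibility does not depend on the geometry of projective space.
Let $Y$ be a projective variety of dimension $n+r$ with $r\ge1$.
Let $H$ be an ample and globally generated line bundle on $Y$, and put $h=c_1(H)$.
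For positive integers $d_1,\ldots,d_r$, we write
\[ S_j=H^0(Y,H^{\otimes d_j})\;,\qquad S=S_1\times\cdots\times S_r\;, \]
and we denote by $X_f\subset Y$ the common zero locus of $f=(f_1,\ldots,f_r)\in S$.
\begin{theorem}\label{thm:ci}
Let $1\le k\le n$.
For all $f$ outside a countable union of closed subsets of $S$ of codimension greater than
\[ k\cdot\min_jd_j-(k+1)(n+1-k)\;, \]
every $k$-dimensional subvariety $Z\subset X_f$ satisfies
\[ [Z]\in d_1\cdots d_r\,h^r\cap H_{2k+2r}(Y,\ZZ)\subset H_{2k}(Y,\ZZ)\;. \]
\end{theorem}
This can be seen as an integral counterpart, for cycle classes, of Nori's connectivity theorem \cite{Nori}.
Let $Z^{2c}(X)$ denote the group of integral Hodge classes of degree $2c$ modulo algebraic classes.
\begin{corollary}\label{cor:ihc}
Let $Y$ be smooth, let $d_1,\ldots,d_r\ge2n$, and let $X=X_f$ be very general.
\begin{enumerate}[label=(\roman*)]
\item For $\frac n2<c<n$, every algebraic class in $H^{2c}(X,\ZZ)$ is the restriction of an integral class on $Y$ and is divisible by $d_1\cdots d_r$.
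In particular, $Z^{2c}(X)\ne0$.
\item If $(Y,H)=(\PP^{n+r},\Ocal(1))$, then $d_1\cdots d_r$ divides the degree of every subvariety of $X$ of positive dimension, and $Z^{2c}(X)\cong\ZZ/d_1\cdots d_r$ for $\frac n2<c<n$.
\end{enumerate}
\end{corollary}
Part (ii) turns the inequality of \cite{CCZ} into a divisibility, valid as soon as all $d_j\ge2n$.
No Hodge theory enters the proof, and we also get:
\begin{theorem}\label{thm:p}
Consider $(Y,H)=(\PP^{n+r},\Ocal(1))$ over an uncountable algebraically closed field of characteristic $p>0$.
For all $f$ outside a countable union of closed subsets of $S$ of codimension at least $\min_jd_j-2n+1$, the prime-to-$p$ part of $d_1\cdots d_r$ divides the degree of every curve on $X_f$.
\end{theorem}
We do not prove anything about the $p$-part.

\subsection{General observations and notation}\label{sect:notation}
Varieties are irreducible, and $\PP(V)$ is the space of lines in $V$.

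For fixed $e$, the forms $f$ such that $X_f$ contains an effective $k$-cycle of degree $e$ form a closed $\mathrm{GL}(V)$-stable subset of $R_d$, because Chow varieties are projective.
The union of these sets over all $e$ with $d\nmid e$ is $\Ecal_k$.
A \emph{component} of $\Ecal_k$ is a maximal irreducible closed subset of $R_d$ contained in $\Ecal_k$.
As $\CC$ is uncountable, it is an irreducible component of one of the sets above.
In particular, it is $\mathrm{GL}(V)$-stable.

Put $c=n+1-k$.
The set $\Lcal_k$ is the image of a vector bundle over the Grassmannian of $k$-planes, so it is irreducible.
For $d\ge2c$ we have
\begin{equation}\label{eq:L}
\codim\Lcal_k=\tbinom{d+k}k-(k+1)c\;.
\end{equation}
Indeed, take coordinates $x_0,\ldots,x_k,y_1,\ldots,y_c$ and $f=\sum y_if_i$ with $f_i=x_0^{2i-2}x_1^{d+1-2i}$.
The products $x_af_i$ are linearly independent, so the plane $\{y=0\}$ is rigid in $X_f$.
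Hence the vector bundle is generically finite over $\Lcal_k$, which gives \eqref{eq:L}.

\subsection{Proof idea and overview}
All our theorems rest on the following statement, in which homology is \'etale homology.
\begin{proposition}\label{prop:key}
Let $Y$, $H$ and $S$ be as above, over an algebraically closed field in which the integer $m\ge1$ is invertible, and let $1\le k\le n$.
Let $\Zcal\subset Y\times Q$ be a flat family of $k$-dimensional closed subschemes over a connected projective scheme $Q$, with class $z\in H_{2k}(Y,\ZZ/m)$.
Suppose that the closed set
\[ \{f\in S\mid\Zcal_q\subset X_f\text{ for some }q\in Q\} \]
has an irreducible component $T$ whose codimension $\delta$ satisfies
\begin{equation}\label{eq:delta}
\delta\le kd_j-(k+1)(n+1-k)\qquad\text{for all }j\;.
\end{equation}
Then $z\in d_1\cdots d_r\,h^r\cap H_{2k+2r}(Y,\ZZ/m)$.
\end{proposition}
A subvariety of the generic member of $T$ is only defined over some cover of $T$, about which we know nothing.
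We encode this cover in a perverse sheaf and restrict it to the family of \emph{all} unions of hyperplane sections.
There, a Mayer--Vietoris resolution breaks $X_f$ into intersections of hyperplanes.
An intersection that omits one of the hyperplanes does not depend on it, and letting this hyperplane vary yields a vanishing theorem.
The intersection of all the hyperplanes has dimension less than $k$ outside a set of large codimension, and algebraic $k$-cycles do not see it there.
Together, these facts allow us to remove the cover.

Reducible degenerations are also used in \cite{Paulsen,CCZ}.
Our vanishing theorem is in the spirit of the connectedness theorems in \cite{FL} and of the use of perverse sheaves to control arbitrary finite covers in \cite{Bhatt}.

Section~\ref{sect:conic} contains the sheaf theory, and section~\ref{sect:key} proves Proposition~\ref{prop:key}.
In section~\ref{sect:ihc} we deduce Theorems~\ref{thm:ci} and~\ref{thm:p} and Corollary~\ref{cor:ihc}.
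Theorem~\ref{thm:main} is proved in section~\ref{sect:lines} by comparing different values of $n$.
Theorem~\ref{thm:planes} is reduced to it in section~\ref{sect:planes}.

\section{Conic sheaves}\label{sect:conic}

In this section and the next, the ground field is that of Proposition~\ref{prop:key}, and $\Lambda=\ZZ/m$.
We work in the bounded derived category of constructible \'etale sheaves of $\Lambda$-modules.
The functors $g_*$, $g_!$, $g^!$ are derived, and Tate twists are omitted.

We use the middle perverse t-structure \cite{BBD}.
Since $\Lambda$ is self-injective, Verdier duality exchanges its two halves.
We need three standard facts \cite[2.2.5, 4.2.4, 4.2.6.2, 4.1.10].
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If $g$ is quasi-finite, then $g_*$ and $g^!$ are left t-exact.
\item\label{P2} If $g$ is smooth of relative dimension $e$, then $g^*[e]$ is t-exact.
If moreover $g$ is surjective with geometrically connected fibres, then the perverse sheaves of the form $g^*M[e]$ are closed under taking subobjects.
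\item\label{P3} If $\iota$ is the inclusion of a Cartier divisor, then $\iota^*[-1]$ is left t-exact.
\end{enumerate}

We say that a complex $K$ on a smooth variety $B$ has \emph{depth} $\ge a$ if $K\in{}^pD^{\ge a+\dim B}$.
For example, $\Lambda_B$ has depth $\ge0$.
If a complex $F$ satisfies
\begin{equation}\label{eq:supp}
\codim\supp\Hcal^i(F)\ge i-e\qquad\text{for all }i\;,
\end{equation}
then $F\in{}^pD^{\le e+\dim B}$.
Hence, for $K$ of depth $\ge a$,
\begin{equation}\label{eq:hom}
\Hom(F,K[t])=0\qquad\text{whenever }t+e<a\;.
\end{equation}

\begin{lemma}\label{lem:pull}
Let $g\colon B'\to B$ be any morphism of smooth varieties.
If $K$ has depth $\ge a$, then so has $g^*K$.
\end{lemma}
\begin{proof}
Factor $g$ through its graph in $B'\times B$.
The projection to $B$ preserves the bound by \ref{P2}.
Locally, the graph embedding is a composition of inclusions of smooth divisors, and each of them preserves the bound by \ref{P3}.
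\end{proof}

A complex on a variety with a $\Gm$-action is \emph{conic} if it lies in the triangulated subcategory generated by the equivariant constructible sheaves.
This property is preserved by pullback along equivariant maps.
By smooth base change, it is also preserved by pushforward along them.

Let $W$ be a vector space of dimension $w\ge1$, with the scaling action, and let $B$ be a smooth variety.
Write $W^\circ=W\setminus\{0\}$.
Let $p\colon B\times W\to B$ be the projection, $\iota$ the zero section, and $u$ the inclusion of $B\times W^\circ$.
The next lemma is the well-known contraction principle, cf.\ \cite{Springer}.

\begin{lemma}\label{lem:contract}
If $K$ is conic on $B\times W$, then $p_*K\to\iota^*K$ is an isomorphism.
\end{lemma}
\begin{proof}
We must show that $p_*u_!u^*K=0$, and we may assume that $u^*K$ is the pullback of a sheaf $M$ on $B\times\PP(W)$.
The blow-up of the zero section is a line bundle over $B\times\PP(W)$.
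Extend $u^*K$ by zero to this line bundle.
By homotopy invariance, its pushforward to $B\times\PP(W)$ is the fibre of $\mathrm{id}\colon M\to M$, which is zero.
Since the blow-up is proper, the claim follows.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $K$ be conic of depth $\ge a$ on $B\times W$, and let $\overline K$ be the cone of $p^*p_*K\to K$.
Then $p^*p_*K$ and $\overline K$ are conic of depth $\ge a$, and $\iota^*\overline K=0$.
\end{lemma}
\begin{proof}
Both complexes are conic.
We have $p_*\overline K=0$, so $\iota^*\overline K=0$ by Lemma~\ref{lem:contract}.
The complex $p^*p_*K\cong p^*\iota^*K$ has depth $\ge a$ by Lemma~\ref{lem:pull}.

Put $b=a+w+\dim B$.
Then $\overline K\in{}^pD^{\ge b-1}$, and ${}^p\Hcal^{b-1}(\overline K)$ is a subobject of ${}^p\Hcal^b(p^*p_*K)$.
By \ref{P2}, it is a pullback from $B$.
As $p_*\overline K=0$, the canonical map ${}^p\Hcal^{b-1}(\overline K)[1-b]\to\overline K$ vanishes by adjunction.
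Thus ${}^p\Hcal^{b-1}(\overline K)=0$.
\end{proof}

\begin{lemma}\label{lem:gain}
Let $K$ be a complex of depth $\ge a$ on $B\times W^s$.
Assume that $K$ is conic for each of the $s$ scaling actions, and that its stalks vanish wherever one of the $s$ vectors is zero.
Then the pushforward of $K|_{B\times(W^\circ)^s}$ to $B$ has depth $\ge a+s(w-1)$.
\end{lemma}
\begin{proof}
Let $s=1$.
By Lemma~\ref{lem:contract} we have $p_*K=0$.
The triangle $\iota_*\iota^!K\to K\to u_*u^*K$ therefore gives
\[ p_*u_*u^*K\cong\iota^!K[1]\;, \]
and the right hand side has depth $\ge a+w-1$ by \ref{P1}.

For larger $s$, we remove one factor at a time.
By Lemma~\ref{lem:contract}, the vanishing hypothesis for a factor $W$ means that the pushforward along this factor is zero.
This property survives restriction to $W^\circ$ and pushforward in another factor, so the induction goes through.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sect:key}

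Put $N=n+r$, $W=H^0(Y,H)$ and $w=\dim W$.
The map $Y\to\PP(W^\vee)$ is finite, so $w\ge N+1$.
Note that \eqref{eq:delta} forces $d_j\ge2$ for all $j$.

For any base $B$, the letter $\pi$ denotes the projection to $B$ from $Y\times B$ or from a subscheme of it.
Let $C=R\Gamma(Y,\Lambda)$, and let $C_B=\pi_*\Lambda_{Y\times B}$ be the associated constant complex.
We regard $z$ as a map $C\to\Lambda[-2k]$.

\subsection{The sheaf of the cover}
Let $\Ical\subset Q\times S$ be the closed set of pairs $(q,f)$ with $\Zcal_q\subset X_f$.
The projection $\rho\colon\Ical\to S$ is proper.
The torus $\Gm^r$ acts on $S$ by scaling the equations, and it preserves $T$.

There are a smooth variety $U$ with an action of $\Gm^r$ and a map $U\to\Ical$ such that the composite
\[ \nu\colon U\to S \]
is equivariant and quasi-finite, with dense image in $T$.
Indeed, a dense open subset $T^\circ\subset T$ is a torus bundle over a locally closed set $T_0\subset\prod\PP(S_j)$, where the product runs over those $j$ for which $f_j$ is not identically zero on $T$.
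The incidence correspondence descends to $T_0$.
Spread out a closed point of its generic fibre to a smooth variety $U_0$ that is quasi-finite over $T_0$, and take $U=U_0\times_{T_0}T^\circ$.

The complex $A=\nu_*\Lambda_U$ is conic for each of the $r$ scaling actions.
By \ref{P1}, it has depth $\ge-\delta$.
Let $p_j$ be the projection of $S$ that forgets $f_j$.
We define
\[ A_0\to A_1\to\cdots\to A_r=A\qquad\text{by}\qquad A_{j-1}=p_j^*p_{j*}A_j\;, \]
and we let $\overline A_j$ be the cone of $A_{j-1}\to A_j$.
All these complexes are conic for each scaling action.
By Lemma~\ref{lem:cone},
\begin{equation}\label{eq:Abar}
\overline A_j\text{ has depth}\ge-\delta\text{ and vanishes on }\{f_j=0\}\;.
\end{equation}
By Lemma~\ref{lem:contract}, the complex $A_0$ is constant.
Each map $A_{j-1}\to A_j$ induces an isomorphism on $R\Gamma(S,-)$.
Hence $A_0=R\Gamma(U,\Lambda)_S$, and $A_0\to A$ is the adjunction map.

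The pullback $\Zcal_\Ical\to\Ical$ of our family is flat, so it has a trace map \cite[XVIII, Th\'eor\`eme~2.9]{SGA4}.
This gives a morphism
\begin{equation}\label{eq:trace}
C_\Ical\to\pi_*\Lambda_{\Zcal_\Ical}\to(R^{2k}\pi_*\Lambda_{\Zcal_\Ical})[-2k]\to\Lambda_\Ical[-2k]
\end{equation}
whose stalks are equal to $z$.
By adjunction, we obtain
\[ \tau\colon C_S\to\rho_*\Lambda_\Ical[-2k]\to A[-2k]\;. \]
Since its source is constant, $\tau$ lifts to a map
\[ \tau_0\colon C_S\to A_0[-2k]\;. \]
Restriction to a point of $U$ defines a map $A_0\to\Lambda_S$.
Its composite with $\tau_0$ is the constant map $z$.

\subsection{Unions of hyperplane sections}
Let $\Sigma_j\subset W^{\otimes d_j}$ be the smooth variety of non-zero pure tensors $\ell_{j1}\otimes\cdots\otimes\ell_{jd_j}$.
Multiplication of sections defines
\[ \sigma\colon\Sigma=\Sigma_1\times\cdots\times\Sigma_r\to S\;. \]

Consider tuples $I=(I_1,\ldots,I_r)$ of non-empty subsets $I_j\subset\{1,\ldots,d_j\}$, and put $|I|=\sum|I_j|$.
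They index the faces of a product of $r$ simplices, the face $I$ having dimension $|I|-r$.
Let
\[ D_I=\{\ell_{ji}(y)=0\text{ for all $j$ and all }i\in I_j\}\subset Y\times\Sigma\;. \]
Let $D'_I\subset D_I$ be the closed set of points at which the fibre of $D_I\to\Sigma$ has local dimension at least $k$.
If $I_j\subset J_j$ for all $j$, then $D'_J\subset D'_I$.
The restriction maps, with the signs of the augmented cellular cochain complex of the product of simplices, therefore define a complex of sheaves
\[ G=\Big[\Lambda_{Y\times\Sigma}\to\bigoplus_{|I|=r}\Lambda_{D'_I}\to\bigoplus_{|I|=r+1}\Lambda_{D'_I}\to\cdots\Big] \]
starting in degree $0$.
Put $F=\pi_*G$.
Projection to the first term gives a map $\varepsilon\colon F\to C_\Sigma$.

The following lemma is the place where the algebraicity of $z$ is used.
\begin{lemma}\label{lem:trace}
The composite $\sigma^*\tau\circ\varepsilon\colon F\to\sigma^*A[-2k]$ is zero.
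\end{lemma}
\begin{proof}
Put $B=\Ical\times_S\Sigma$.
By proper base change and adjunction, it suffices to show that $\varepsilon$ and \eqref{eq:trace} compose to zero after pullback to $B$.
Let $G_\Zcal$ be the pullback of $G$ to $\Zcal_B$.
The composite in question factors through
\begin{equation}\label{eq:top}
\pi_*G_\Zcal\to\pi_*\Lambda_{\Zcal_B}\to(R^{2k}\pi_*\Lambda_{\Zcal_B})[-2k]\;.
\end{equation}

For a bounded complex $M$ of sheaves on $\Zcal_B$, let $\Theta(M)$ be the complex obtained by applying $R^{2k}\pi_*$ to each term.
Since $R^i\pi_*=0$ for $i>2k$, there is a map $\pi_*M\to\Theta(M)[-2k]$ that is natural in $M$.
To construct it, take the direct image of the Godement resolution of each term, apply the canonical truncation in degrees $\le2k$, project to the top cohomology sheaf, and pass to total complexes.
Thus \eqref{eq:top} factors through $\Theta(G_\Zcal)[-2k]$, and it is enough to prove that $\Theta(G_\Zcal)$ is acyclic.

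Let $b$ be a geometric point of $B$.
For a closed subset $D\subset\Zcal_b$, the group $H^{2k}(D,\Lambda)$ has one summand $\Lambda$ for each $k$-dimensional irreducible component $Z$ of $\Zcal_b$ contained in $D$, compatibly with restriction.
So $\Theta(G_\Zcal)_b$ is a direct sum of complexes indexed by these $Z$.
As $\dim Z=k$, the component $Z$ lies in the fibre of $D'_I$ if and only if it lies in the fibre of $D_I$.
This happens if and only if
\[ I_j\subset\{i\mid\ell_{ji}\text{ vanishes on }Z\}\qquad\text{for all }j\;. \]
The sets on the right are non-empty, because $Z$ is irreducible and $\prod_i\ell_{ji}$ vanishes on it.
The summand indexed by $Z$ is therefore the augmented cochain complex of a non-empty product of simplices, which is acyclic.
\end{proof}

\begin{lemma}\label{lem:excess}
For $t,b\ge0$, the set of $(\ell_1,\ldots,\ell_t)\in W^t$ whose common zero locus in $Y$ has dimension at least $b$ has codimension at least $(b+1)(t-N+b)$.
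\end{lemma}
\begin{proof}
Take a tuple in this set.
Choose a chain $Y=Y_0\supset Y_1\supset\cdots\supset Y_t$, where $Y_i$ is an irreducible component of $\{\ell_1=\cdots=\ell_i=0\}$ and $\dim Y_t\ge b$.
At most $N-b$ of the inclusions are strict.
So for at least $t-N+b$ indices $i$, the section $\ell_i$ vanishes on a component of dimension $\ge b$ of $\{\ell_1=\cdots=\ell_{i-1}=0\}$.
For given $\ell_1,\ldots,\ell_{i-1}$, this confines $\ell_i$ to finitely many linear subspaces.
These have codimension at least $b+1$, since $Y\to\PP(W^\vee)$ is finite.
\end{proof}

\begin{lemma}\label{lem:vanish}
For every $j$, we have $\Hom(F,\sigma^*\overline A_j[-2k-1])=0$.
\end{lemma}
\begin{proof}
Put $K=\sigma^*\overline A_j$.
The complex $F$ is an iterated extension of $C_\Sigma$ and of the complexes $\pi_*\Lambda_{D'_I}[r-1-|I|]$.
It therefore suffices to show
\begin{align}
\Hom(\pi_*\Lambda_{D'_I},K[t])&=0\qquad\text{for all }t\le|I|-r-2k\;,\label{eq:v1}\\
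\Hom(C_\Sigma,K[t])&=0\qquad\text{for all }t\le-2k-1\;.\label{eq:v2}
\end{align}
We may check this after pullback to the torus bundle
\[ \widetilde\Sigma=(W^\circ)^{d_1+\cdots+d_r}\to\Sigma\;. \]
Indeed, for a $\Gm$-torsor $B'\to B$ and complexes $F',K'$ on $B$, the Gysin sequence
\[ \Hom_B(F',K'[t-2])\to\Hom_B(F',K'[t])\to\Hom_{B'}(F',K'[t]) \]
shows by induction on $t$ that vanishing in all degrees up to a given one descends from $B'$ to $B$.

Fix $I$ and put $s=d_j-|I_j|$.
Write $\widetilde\Sigma=B\times(W^\circ)^s$, where the last $s$ factors are the $\ell_{ji}$ with $i\notin I_j$.
The pullback of $\pi_*\Lambda_{D'_I}$ to $\widetilde\Sigma$ comes from a complex $F_I$ on $B$.
The multiplication map extends to $B\times W^s\to S$.
By \eqref{eq:Abar} and Lemma~\ref{lem:pull}, the pullback of $\overline A_j$ along this map satisfies the hypotheses of Lemma~\ref{lem:gain} with $a=-\delta$.
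So the pushforward $K_I$ of $K|_{\widetilde\Sigma}$ to $B$ has depth $\ge s(w-1)-\delta$.
By adjunction, the group we have to consider is $\Hom(F_I,K_I[t])$.

At a point of $B$ where $\Hcal^i(F_I)\ne0$, the fibre of $D_I$ has some dimension $b\ge\max(k,i/2)$.
By Lemma~\ref{lem:excess}, the points with a given $b\ge k$ have codimension at least $(k+1)(|I|-N+b)$.
Since $k\ge1$, the function $2b-(k+1)(|I|-N+b)$ of $b$ is non-increasing.
Hence $F_I$ satisfies \eqref{eq:supp} with
\[ e=2k+(k+1)(N-k-|I|)\;. \]
Now $|I|\ge d_j-s+r-1$.
For $t\le|I|-r-2k$, the assumption \eqref{eq:delta} gives
\begin{align*}
t+e+\delta&\le(k+1)(N-k)-k|I|-r+\delta\\
&\le(k+1)(n+1-k)-1-k(d_j-s)+\delta\\
&<ks\le s(w-1)\;.
\end{align*}
Thus \eqref{eq:v1} follows from \eqref{eq:hom}.

For \eqref{eq:v2}, we argue in the same way with $s=d_j$ and $e=2N$.
For $t\le-2k-1$, we have
\[ t+e+\delta<2(N-k)+kd_j\le d_jN\le d_j(w-1)\;.\qedhere \]
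\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Lemma~\ref{lem:vanish}, each of the maps
\[ \Hom(F,\sigma^*A_{j-1}[-2k])\to\Hom(F,\sigma^*A_j[-2k]) \]
is injective.
Lemma~\ref{lem:trace} therefore implies $\sigma^*\tau_0\circ\varepsilon=0$.
Composing with $A_0\to\Lambda_S$, we get $z\circ\varepsilon=0$.

Let $E$ be the total space of $\bigoplus_jH^{\otimes d_j}$, and let $E^\circ$ be the complement of its zero section.
Let $\Ucal\subset Y\times\Sigma$ be the preimage of $E^\circ$ under the evaluation map.
Since $\Ucal$ meets no $D_I$, the natural map $\pi_!\Lambda_\Ucal\to C_\Sigma$ factors through $\varepsilon$.
So the composite
\[ \pi_!\Lambda_\Ucal\to C_\Sigma\xrightarrow{\ z\ }\Lambda_\Sigma[-2k] \]
is zero.
By Verdier duality, this says that the pullback of $z$ along the smooth map $\Ucal\to Y$ vanishes in the Borel--Moore group $H^{\mathrm{BM}}_{2k+2\dim\Sigma}(\Ucal,\Lambda)$.

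Projection to $([\ell_{j2}],\ldots,[\ell_{jd_j}])$ identifies $\Sigma_j$ with the complement of the zero section in the vector bundle $\overline\Sigma_j=W\otimes\Ocal(-1,\ldots,-1)$ over $\PP(W)^{d_j-1}$.
The evaluation map extends to $Y\times\prod\overline\Sigma_j$.
Let $\Vcal$ be the open subset where it takes values in $E^\circ$ and where $\ell_{ji}(y)\ne0$ for all $j$ and all $i\ge2$.
Then
\[ \dim(\Vcal\setminus\Ucal)\le N+\dim\Sigma-w<\dim\Sigma\;, \]
so the pullback of $z$ to $\Vcal$ vanishes as well.

The map $\Vcal\to E^\circ$ is a composition of affine space bundles.
Indeed, each $[\ell_{ji}]$ with $i\ge2$ ranges over the complement of a hyperplane in $\PP(W)$, and each $\ell_{j1}$ is then subject to one affine linear condition.
Hence the pullback of $z$ to $E^\circ$ vanishes.
We conclude by the Gysin sequence
\begin{equation}\label{eq:gysin}
H_{2k+2r}(Y,\Lambda)\xrightarrow{\ c_r(E)\ }H_{2k}(Y,\Lambda)\to H^{\mathrm{BM}}_{2k+2r}(E^\circ,\Lambda)\;,
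\end{equation}
in which $c_r(E)=d_1\cdots d_r\,h^r$.
\end{proof}

\section{Complete intersections and the integral Hodge conjecture}\label{sect:ihc}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
Let $Q$ be a connected component of the Hilbert scheme of $k$-dimensional subschemes of $Y$.
Suppose that the class $z\in H_{2k}(Y,\ZZ)$ of its members does not lie in $c_r(E)\cap H_{2k+2r}(Y,\ZZ)$.
By the integral version of \eqref{eq:gysin}, the image of $z$ in the finitely generated group $H^{\mathrm{BM}}_{2k+2r}(E^\circ,\ZZ)$ is non-zero.
Choose $m$ such that this image is not divisible by $m$.
It then remains non-zero with coefficients in $\ZZ/m$, so the reduction of $z$ violates the conclusion of Proposition~\ref{prop:key}.

Hence the $f$ for which $X_f$ contains a member of $Q$ form a closed set of codimension greater than $k\min_jd_j-(k+1)(n+1-k)$.
There are only countably many $Q$.
\end{proof}

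\begin{proof}[Proof of Corollary~\ref{cor:ihc}]
For $1\le k\le n$ we have $2nk\ge(k+1)(n+1-k)$, so Theorem~\ref{thm:ci} applies to the very general $X$.
Let $\frac n2<c<n$ and $k=n-c$.
By the Lefschetz hyperplane theorem and Poincar\'e duality,
\[ H^{2c}(X,\ZZ)\cong H_{2k}(X,\ZZ)\cong H_{2k}(Y,\ZZ)\;. \]
Under this isomorphism, the classes restricted from $Y$ correspond to the subgroup $d_1\cdots d_r\,h^r\cap H_{2k+2r}(Y,\ZZ)$.
This proves the first assertion of (i).
An integral class that is primitive and proportional to $h^c$ modulo torsion is a Hodge class not divisible by $d_1\cdots d_r$, so it is not algebraic.

For $Y=\PP^{n+r}$, the subgroup in question is $d_1\cdots d_r\ZZ\subset\ZZ$ for every $1\le k\le n$.
It is generated by a linear section of $X$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Let $m$ be the prime-to-$p$ part of $d_1\cdots d_r$.
Apply Proposition~\ref{prop:key} with $k=1$ to those connected components of the Hilbert scheme of curves whose degree is not divisible by $m$.
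\end{proof}

\section{Hypersurfaces containing a line}\label{sect:lines}

We return to hypersurfaces over $\CC$.
Theorem~\ref{thm:ci} with $k=r=1$ gives
\begin{equation}\label{eq:bound}
\codim T\ge d-2n+1\qquad\text{for every irreducible closed }T\subset\Ecal_1\;.
\end{equation}
We improve this for $T\not\subset\Lcal_1$ by passing from $n$ to $n+1$.
The idea of comparing codimensions in this way comes from the Grassmannian technique of Riedl and Yang \cite{RY}.
Coskun and Riedl \cite{CR} studied the families for which the change in codimension is small.

Let $T\subset R_d$ be irreducible, closed and $\mathrm{GL}(V)$-stable.
Put $V^+=V\oplus\CC$, and let $T^+\subset\Sym^d(V^+)^\vee$ be the closure of
\[ \mathrm{GL}(V^+)\cdot\{f^+\mid f^+|_V\in T\}\;. \]
This set is irreducible and $\mathrm{GL}(V^+)$-stable.

We let $\Sym V^\vee$ act on $\Sym V$ by differentiation, and we write $g\circ\phi$ for this action.
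For a smooth point $f\in T$, let $M_f\subset\Sym^dV$ be the annihilator of the tangent space $T_fT$.
Its dimension is $\codim T$.

We use Atkinson's classification \cite{Atkinson}, \cite[Theorem~1.1]{EH} of the linear spaces of maps $M\to V$ of rank at most $2$.
There are two possibilities for such a space.
Either all its members send a fixed subspace $M'\subset M$ into a fixed subspace $V'\subset V$, where $\codim M'+\dim V'\le2$.
Or, in suitable bases, it consists of the skew-symmetric $3\times3$ matrices bordered by zeros.

\begin{lemma}\label{lem:binary}
Suppose that $d\ge2$, $\codim T\ge3$ and $\codim T^+\ge\codim T-2$.
Then for each smooth point $f\in T$ there is a two-dimensional subspace $L\subset V$ with $M_f\subset\Sym^dL$.
\end{lemma}
\begin{proof}
Let $y$ be the new coordinate on $V^+$, and let $g\in R_{d-1}$.
Consider the action map that defines $T^+$ at the smooth point $(1,f+yg)$ of its source.
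The image of its differential contains all forms whose restriction to $V$ lies in $T_fT+gR_1$.
Therefore
\[ \codim T^+\le\codim(T_fT+gR_1)\;, \]
so multiplication by $g$ has rank at most $2$ as a map $R_1\to R_d/T_fT$.
Its transpose is the map $M_f\to V$, $\phi\mapsto g\circ\phi$.
We apply the classification to these maps.

If $g\circ\phi\in V'$ for all $g\in R_{d-1}$, then $\phi\in\Sym^dV'$.
In the first case of the classification, we thus have $M'\subset\Sym^dV'$.
If $\dim V'\le1$, this gives $\dim M_f\le2$, contrary to our assumption.
So $\dim V'=2$ and $M'=M_f$, as desired.

In the second case, we obtain non-zero forms $\phi_1,\phi_2,\phi_3$ of degree $d$ in three variables with $\partial_a\phi_b=-\partial_b\phi_a$.
Then $\partial_a\partial_b\phi_c$ is symmetric in $a,b$ and skew-symmetric in $b,c$, hence zero.
This is impossible for $d\ge2$.
\end{proof}

\begin{lemma}\label{lem:line}
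Suppose that $d\ge2n+2$ and $\codim T\ge d-2n+1$.
If the conclusion of Lemma~\ref{lem:binary} holds, then $T\subset\Lcal_1$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the conormal variety of $T$, that is, the closure of the set of pairs $(f,\phi)$ with $f$ a smooth point of $T$ and $\phi\in M_f$.
Let $T^\vee\subset\Sym^dV$ be the closure of its second projection.
By the biduality theorem \cite[Chapter~1, Theorem~1.1]{GKZ}, the fibre of $\mathcal N$ over a smooth point $\phi\in T^\vee$ is the annihilator of $T_\phi T^\vee$.

Take a general point $(f,\phi)\in\mathcal N$.
Since $\dim M_f\ge2$, the form $\phi$ is not a $d$-th power.
So the subspace $L$ with $\phi\in\Sym^dL$ is unique, namely $L=R_{d-1}\circ\phi$.
Choose coordinates $x_0,x_1,y_1,\ldots,y_n$ with $L=\{y=0\}$.
We will show that $f|_L=0$.

We have $T^\vee\subset\bigcup_{\dim L'=2}\Sym^dL'$, and near $\phi$ the subspace $L'$ is a regular function of the form.
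Hence
\[ T_\phi T^\vee\subset\Sym^dL+V\cdot(x_0\circ\phi)+V\cdot(x_1\circ\phi)\;. \]
Let $\Gamma\subset\CC[x_0,x_1]_{d-1}$ be the annihilator of $x_0\circ\phi$ and $x_1\circ\phi$, so that $\dim\Gamma\ge d-2$.
The spaces $y_i\Gamma$ annihilate $T_\phi T^\vee$.
By biduality,
\[ (f',\phi)\in\mathcal N\qquad\text{for all }f'=f+\sum y_ig_i\text{ with }g_i\in\Gamma\;. \]
For general $g_i$, the point $f'$ is smooth on $T$.
Since $\phi\in M_{f'}$, our hypothesis gives $M_{f'}\subset\Sym^dL$.

As $T$ is $\mathrm{GL}(V)$-stable, $T_{f'}T$ contains $f'$ and all $x_a\,\partial f'/\partial y_i$.
Put $f_i=(\partial f/\partial y_i)|_L$.
Then $M_{f'}$ annihilates the $2n+1$ binary forms
\[ f|_L\qquad\text{and}\qquad x_a(f_i+g_i)\quad(a=0,1;\ i=1,\ldots,n)\;. \]
Since $\dim M_{f'}\ge d+1-2n$, they span a space of dimension at most $2n$.

It remains to show that for general $g_i$, the $2n$ forms $x_a(f_i+g_i)$ are linearly independent modulo $f|_L$.
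This is an open condition, and we satisfy it by choosing the $g_i$ one after another.
At each step, $f|_L$ and the forms already chosen span a space $\Delta$ of dimension at most $2n-1$.
We must avoid the forms $g$ of degree $d-1$ with $\ell g\in\Delta$ for some non-zero linear form $\ell$.
A non-zero binary form has only finitely many linear factors up to scalars, so these $g$ form a set of dimension at most $2n-1<d-2$.
This set cannot contain $f_i+\Gamma$, and a suitable $g_i$ exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:L} and \eqref{eq:bound}, the set $\Lcal_1$ is a component of codimension $d-2n+1$.
Fix $d$.
We prove by descending induction on $n\le\lfloor d/2\rfloor$ that
\[ \codim T\ge\lfloor 3d/2\rfloor-3n+1 \]
for every irreducible closed $\mathrm{GL}(V)$-stable set $T\subset\Ecal_1$ with $T\not\subset\Lcal_1$.
For $n=\lfloor d/2\rfloor$, this is \eqref{eq:bound}.

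Let $d\ge2n+2$.
All members of $T$ contain an effective $1$-cycle of some fixed degree not divisible by $d$, and so do all members of $T^+$.

Take $f\in T$ such that $X_f$ contains no line.
Consider its extensions $f+yg$, where $g$ is a form of degree $d-1$ on $V^+$.
The lines in $\PP(V^+)$ that meet $X_f$ and do not lie in $\PP(V)$ form a family of dimension $2n+1$.
Containing one of them imposes $d>2n+1$ conditions on $g$.
So the general extension contains no line, and the induction hypothesis applies to $T^+$.

By \eqref{eq:bound} we have $\codim T\ge d-2n+1\ge3$.
Since $T\not\subset\Lcal_1$, Lemmas~\ref{lem:binary} and~\ref{lem:line} yield
\[ \codim T\ge\codim T^++3\ge\lfloor 3d/2\rfloor-3n+1\;.\qedhere \]
\end{proof}

\section{Cycles of higher dimension}\label{sect:planes}

We use the following case of Green's hyperplane restriction theorem \cite[Theorem~1]{GreenRes}.
Let $j\ge2$ and $0\le a\le d$.
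If a linear subspace of $R_d$ has codimension less than $\sum_{i=a}^d\binom{i+j-1}i$, then its restriction to a general hyperplane has codimension less than $\sum_{i=a}^d\binom{i+j-2}i$.
For $a=0$, these sums are $\binom{d+j}j$ and $\binom{d+j-1}{j-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
Put $c=n+1-k$, so that $d\ge6c$.
Let $T$ be a component of $\Ecal_k$ with $\codim T<\binom{d+k}k$.
By \eqref{eq:L}, it suffices to prove that $T\subset\Lcal_k$.

For a subspace $P\subset V$ of dimension $c+2$, let $T_P\subset\Sym^dP^\vee$ be the closure of $\{f|_P\mid f\in T\}$.
Since $T$ is $\mathrm{GL}(V)$-stable, all choices of $P$ are equivalent.
The members of $T$ contain an effective $k$-cycle of a fixed degree $e$ with $d\nmid e$.
Their general linear sections of codimension $k-1$ contain an effective $1$-cycle of degree $e$.
This condition is closed, so $T_P$ lies in the locus $\Ecal_1$ for hypersurfaces of dimension $c$.

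Apply Green's theorem $k-1$ times to the tangent space of $T$ at a smooth point.
This gives
\[ \codim T_P\le d<\lfloor 3d/2\rfloor-3c+1\;. \]
By Theorem~\ref{thm:main}, every member of $T_P$ contains a line.

Suppose that $g\in\Sym^dP^\vee$ vanishes on $L=\{y=0\}$, where $x_0,x_1,y_1,\ldots,y_c$ are coordinates on $P$.
Put $g_i=(\partial g/\partial y_i)|_L$.
Call the line \emph{regular} if there is no non-trivial relation $\sum q_ig_i=0$ with quadratic binary forms $q_i$.
In that case there is no relation with linear or constant coefficients either.
Each point $[q_1:\cdots:q_c]\in\PP^{3c-1}$ imposes at least $d$ conditions on $(g_1,\ldots,g_c)$.
So the forms with a non-regular line have codimension at least
\[ (d+1)+(d-3c+1)-2c>d\;. \]
Therefore all lines on a general member of $T_P$ are regular.

Fix a general $f\in T$.
For general $P$, the section $X_f\cap\PP(P)$ contains a line, and all its lines are regular.
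Choose an irreducible component $\Phi$ of the variety of lines on $X_f$ such that
\[ \{(L,P)\mid L\in\Phi,\ L\subset P\} \]
dominates the Grassmannian of subspaces $P$.
Containing a given $L$ imposes $2(k-1)$ conditions on $P$, so $\dim\Phi\ge2k-2$.

Take a general pair $(L,P)$, and define the $g_i$ as above for $g=f|_P$.
Let $e_0,e_1$ be the basis of $L$ dual to $x_0,x_1$.
Consider the linear map
\[ \mu\colon V/L\to\CC[x_0,x_1]_{d-1}\;,\qquad v\mapsto(\partial_vf)|_L\;. \]
Every $\psi\in T_L\Phi\subset\Hom(L,V/L)$ satisfies
\begin{equation}\label{eq:fano}
x_0\,\mu(\psi e_0)+x_1\,\mu(\psi e_1)=0\;.
\end{equation}
By generic smoothness, every first order deformation of $P$ lifts to one of the pair $(L,P)$.
Thus $T_L\Phi\to\Hom(L,V/P)$ is surjective.
For each $v\in V/L$, equation \eqref{eq:fano} therefore gives linear forms $a_i,b_i$ with
\[ x_0\,\mu(v)=\sum a_ig_i\;,\qquad x_1\,\mu(v)=\sum b_ig_i\;. \]
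Regularity implies $x_1a_i=x_0b_i$.
So $a_i$ is a multiple of $x_0$, and $\mu(v)$ lies in the span of $g_1,\ldots,g_c$.
Hence $\mu$ has rank $c$, and its kernel has dimension $k-1$.
As the $g_i$ have no relation with linear coefficients, \eqref{eq:fano} now shows that $\psi(L)\subset\ker\mu$ for all $\psi\in T_L\Phi$.

It follows that the map from the universal line over $\Phi$ to $\PP(V)$ has generic rank at most $k$.
So the lines of $\Phi$ sweep out a variety $Z\subset X_f$ of dimension at most $k$.
The pairs of distinct points lying on a common line of $\Phi$ form a subset of $Z\times Z$ of dimension $\dim\Phi+2\ge2k$.
Thus $\dim Z=k$, and $Z$ contains the line through two general points of $Z$.
We conclude that $Z$ is a $k$-plane.
\end{proof}

\begin{remark}\label{rem:short}
It is natural to ask whether $\Ecal_k$ and $\Lcal_k$ have the same codimension for all $n$, $k$ and $d\ge3$.
Theorem~\ref{thm:main} settles this for $k=1$.
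For $k\ge2$ and $d<6c$, where $c=n+1-k$, our arguments do not decide it.
For all $d\ge2c$, we can still combine \eqref{eq:bound} for $T_P$ with Green's theorem for $a=2c$.
This shows that every component $T$ of $\Ecal_k$ satisfies
\[ \codim T\ge\binom{d+k}k-\binom{2c+k-1}k\;. \]
\end{remark}

\begin{thebibliography}{SGA4}

\bibitem[Atk83]{Atkinson}
M.~D. Atkinson, \emph{Primitive spaces of matrices of bounded rank. II}, J. Austral. Math. Soc. Ser. A \textbf{34} (1983), 306--315.

\bibitem[BBD82]{BBD}
A.~A. Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BCC92]{Trento}
E.~Ballico, F.~Catanese and C.~Ciliberto (eds.), \emph{Trento examples}, in: Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992, 134--139.

\bibitem[Bha20]{Bhatt}
B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

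\bibitem[CCZ24]{CCZ}
N.~Chen, B.~Church and J.~Zhao, \emph{Curves on complete intersections and measures of irrationality}, with an appendix by M.~Swaminathan, arXiv:2406.12101.

\bibitem[CR22]{CR}
I.~Coskun and E.~Riedl, \emph{Clustered families and applications to Lang-type conjectures}, Proc. Lond. Math. Soc. \textbf{125} (2022), 1353--1376.

\bibitem[DHS94]{DHS}
O.~Debarre, K.~Hulek and J.~Spandaw, \emph{Very ample linear systems on abelian varieties}, Math. Ann. \textbf{300} (1994), 181--202.

\bibitem[EH88]{EH}
D.~Eisenbud and J.~Harris, \emph{Vector spaces of matrices of low rank}, Adv. Math. \textbf{70} (1988), 135--155.

\bibitem[FL81]{FL}
W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, in: Algebraic geometry (Chicago, 1980), Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem[GH85]{GH}
P.~Griffiths and J.~Harris, \emph{On the Noether--Lefschetz theorem and some remarks on codimension-two cycles}, Math. Ann. \textbf{271} (1985), 31--51.

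\bibitem[GKZ94]{GKZ}
I.~M. Gelfand, M.~M. Kapranov and A.~V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Gre88]{Green88}
M.~Green, \emph{A new proof of the explicit Noether--Lefschetz theorem}, J. Differential Geom. \textbf{27} (1988), 155--159.

\bibitem[Gre89a]{Green89}
M.~Green, \emph{Components of maximal dimension in the Noether--Lefschetz locus}, J. Differential Geom. \textbf{29} (1989), 295--302.

\bibitem[Gre89b]{GreenRes}
M.~Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, in: Algebraic curves and projective geometry, Lecture Notes in Math. 1389, Springer, 1989, 76--86.

\bibitem[Nor93]{Nori}
M.~V. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. \textbf{111} (1993), 349--373.

\bibitem[Otw03]{Otwinowska}
A.~Otwinowska, \emph{Composantes de petite codimension du lieu de Noether--Lefschetz: un argument asymptotique en faveur de la conjecture de Hodge pour les hypersurfaces}, J. Algebraic Geom. \textbf{12} (2003), 307--320.

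\bibitem[Pau22]{Paulsen}
M.~Paulsen, \emph{On the degree of algebraic cycles on hypersurfaces}, J. Reine Angew. Math. \textbf{790} (2022), 137--148.

\bibitem[RY22]{RY}
E.~Riedl and D.~Yang, \emph{Applications of a Grassmannian technique to hyperbolicity, Chow equivalency, and Seshadri constants}, J. Algebraic Geom. \textbf{31} (2022), 1--12.

\bibitem[SGA4]{SGA4}
M.~Artin, A.~Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas. Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[Spr84]{Springer}
T.~A. Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1984), 271--282.

\bibitem[Voi88]{Voisin}
C.~Voisin, \emph{Une pr\'ecision concernant le th\'eor\`eme de Noether}, Math. Ann. \textbf{280} (1988), 605--611.

\bibitem[Wu90]{Wu}
X.~Wu, \emph{On a conjecture of Griffiths--Harris generalizing the Noether--Lefschetz theorem}, Duke Math. J. \textbf{60} (1990), 465--472.

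\end{thebibliography}

\end{document}
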